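\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assu}{Assumption}
\renewcommand{\theassu}{A\arabic{assu}}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diag}{\operatorname{diag}}

\title{Polynomial time posterior sampling in high-dimensional generalised linear models throughout the uniqueness regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider generalised linear models with Gaussian covariates, a Gaussian prior and a bounded, non-concave log-likelihood, when the sample size is proportional to the dimension. We prove that the posterior can be sampled in polynomial time, without an initialiser and with vanishing total variation error, whenever the scalar fixed point equation of the model has a unique non-degenerate solution. This is the threshold predicted in statistical physics. It includes models for which diffusion based samplers meet a first order phase transition. The algorithm trades the observations for synthetic Gaussian side information and then restores them by Langevin MCMC. The main step is a sharp decorrelation estimate for the Langevin diffusion which uses neither log-concavity nor a functional inequality.
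\end{abstract}

\section{Introduction}

Bayesian inference in regression models with many parameters depends on algorithms that draw from the posterior distribution. For a concave log-likelihood and a Gaussian prior, Langevin algorithms do this at a cost polynomial in the sample size $n$ and the dimension $p$ \cite{Dal}. Without concavity, Markov chains can need exponential time even for unimodal targets \cite{BMNW}. It is a basic problem to decide for which models efficient sampling is possible.

One approach, due to Nickl and Wang \cite{NW} and developed for generalised linear models (GLMs) by Altmeyer \cite{Alt}, exploits posterior contraction. The posterior concentrates on a small ball on which it is log-concave, and a Langevin algorithm started in that ball is efficient. Suitable initialisers are constructed in \cite{Alt} for GLMs and in \cite{Wang} for elliptic inverse problems. The guarantees in \cite{NW,Alt} require $p$ to be at most a small power of $n$.

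We study the regime $n/p\to\delta\in(0,\infty)$, in which the posterior does not contract. For Gaussian covariates and a standard Gaussian prior, the limiting posterior variance per coordinate solves
\begin{equation}\label{eq:fp}
V\bigl(1+\delta I(V)\bigr)=1,
\end{equation}
where $I$ is a scalar Fisher information \cite{BKMMZ}. Statistical physics predicts that efficient sampling ends where \eqref{eq:fp} acquires a second stable solution. Beyond that point either estimation itself is believed to be hard, or the posterior is expected to shatter into exponentially many clusters \cite{ZK,GDKZ}.

Rigorous results fall short of this prediction. For linear regression, Montanari and Wu treat large $\delta$, in normalised Wasserstein distance \cite{MW1} and, by a log-concave decomposition, in total variation \cite{MW2}. Cui, Yu and Liu \cite{CYL} reach the threshold of approximate message passing (AMP), with an error $o(p)$ in a smoothed Kullback--Leibler divergence. The samplers of \cite{MW1,CYL} use algorithmic stochastic localisation \cite{EMS}. For mean field spin models this method now gives total variation guarantees \cite{HMP,DLSS,LSS}, see also \cite{Li,HMRW,DHMR} for related samplers. Localisation reveals Gaussian side information of increasing strength $t$, which replaces \eqref{eq:fp} by $V(1+t+\delta I(V))=1$, and its analysis needs uniqueness \emph{for every} $t\ge0$. Ghio et al.\ \cite{GDKZ} observed that this requirement can fail inside the predicted feasible regime, and argued that diffusion and autoregressive samplers then break down.

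In this work we prove that uniqueness at $t=0$ suffices (Theorem~\ref{thm:main}). The error is measured in total variation, no initialiser is assumed, and the marginal likelihood is obtained up to a factor $1+o(1)$. No condition is placed on other sample sizes or on other values of $t$.

The proof has two main ideas. First, one can remove observations and add side information at such rates that the solution of \eqref{eq:fp} does not move. Uniqueness is automatic along this path. The algorithm descends it by short localisation steps and climbs back by restoring the observations one at a time. Second, restoring an observation only requires the Langevin diffusion to forget a few low degree statistics of its starting point. We show that it does so up to an error $O(1/p)$ (Theorem~\ref{thm:decor}). The errors add up to $O(\log p)$, and importance sampling removes them at polynomial cost.

Several ingredients have precedents. The path is an algorithmic version of the interpolation used to prove replica formulas \cite{BKMMZ}. Adding observations with intermediate MCMC moves goes back to \cite{Neal,Chopin}, and the correction of a localisation sampler by weights on path space is used in \cite{DLSS,LSS}. Lemma~\ref{lem:free} is a version of an estimate of Eldan \cite{Eldan}. Gaussian comparison after conditioning on AMP iterates is due to Celentano \cite{Cel}, and the leave-one-out computations belong to the cavity method \cite{Tal}. Relating correlation times to a static recursion is in the spirit of \cite{MS}.

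The result has limits. It concerns Gaussian designs and priors and bounded log-likelihoods, so it complements rather than contains \cite{Alt}. The exponent of the running time is large and depends on the model. We do not prove hardness outside the uniqueness regime.

Section~\ref{sec:main} states the main theorem and analyses the algorithm. Section~\ref{sec:appl} gives examples, and Section~\ref{sec:proofs} contains the deferred proofs.

We write $|\cdot|$ for Euclidean norms of vectors and tensors, and $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$ for the operator and Frobenius norms. Constants $c,C>0$ depend only on the likelihood and on $\delta$, while $C_\eps$ may also depend on an accuracy $\eps$. All statements are for large $p$. Given a probability measure $\mu$, we write $\la f\ra=\int f\,d\mu$, $\la f,g\ra=\la f\cdot g\ra$ and $\|f\|^2=\la f,f\ra$.

\section{General sampling guarantees}\label{sec:main}

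\subsection{The model}

Let $\nu$ be a probability measure on $\R$. We observe independent pairs $(x_i,Y_i)$, $i\le n$, where $x_i\sim N(0,I_p/p)$ and, given $x_i$, the response $Y_i$ has the $\nu$-density $y\mapsto e^{\ell(y,x_i\cdot\theta_0)}$. Let $X$ be the matrix with rows $x_i$ and set $\ell_k(\theta)=\sum_{i\le k}\ell(Y_i,x_i\cdot\theta)$. For the prior $\Pi=N(0,I_p)$ the posterior is
\[
\Pi(d\theta|X,Y)=Z^{-1}e^{\ell_n(\theta)}\Pi(d\theta),\qquad Z=\int e^{\ell_n}\,d\Pi .
\]

\begin{assu}[regularity]\label{A1}
The function $z\mapsto\ell(y,z)$ and its first five derivatives are bounded, uniformly in $y$.
\end{assu}

\begin{example}
This holds for binary regression with any success probability that has bounded derivatives and stays away from $0$ and $1$. It also holds for $Y_i=f(x_i\cdot\theta_0)+\text{noise}$, with Student or logistic noise, if $f$ and its derivatives are bounded. No monotonicity is required.
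\end{example}

For $\omega\in\R$, $V\in[0,1]$ and $N\sim N(0,1)$ put
\[
\phi_y(\omega,V)=\partial_\omega\log\E e^{\ell(y,\omega+\sqrt VN)},\qquad \phi'=\partial_\omega\phi .
\]
Under the tilted law proportional to $e^{\ell(y,z)}N(\omega,V)(dz)$, the score $\partial_z\ell$ has mean $\phi$, and $z$ has mean $\omega+V\phi$ and variance $V(1+V\phi')$. As the tilt is bounded, $c\le1+V\phi'\le C$. We may therefore define $\psi$ and $D$ by
\[
\psi_y(\omega+V\phi,V)=\phi,\qquad D_y=-\partial_z\psi_y,\quad\text{so that}\quad D_y(\omega+V\phi,V)=\frac{-\phi'}{1+V\phi'} .
\]
The functions $\phi,\phi',\psi,D$ are bounded and Lipschitz in both arguments, uniformly in $y$, and $1+VD\ge c$. On vectors they act coordinatewise, with $y=Y_i$.

Let $\mathsf E_V$ be the expectation under which $\omega\sim N(0,1-V)$, $z\sim N(\omega,V)$ and $Y$ has density $e^{\ell(\cdot,z)}$. Set $I(V)=\mathsf E_V\phi_Y(\omega,V)^2$. Then
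\begin{equation}\label{eq:info}
\mathsf E_V[\phi|\omega]=0,\qquad \mathsf E_V\phi'=-I(V),\qquad \mathsf E_V\phi'^2=-I'(V).
\end{equation}
The first two are the usual information identities. For the third, realise $\omega$ and $z$ as the values at times $1-V$ and $1$ of a Brownian motion. Then $\phi$ is the conditional mean of the score given $Y$ and the path up to time $1-V$. It is thus a martingale, and its quadratic variation has density $\phi'^2$.

\subsection{Main assumption and main result}

Define $\Gamma_{\delta,t}(V)=V(1+t+\delta I(V))-1$. Since $\Gamma_{\delta,0}(0)<0\le\Gamma_{\delta,0}(1)$, equation \eqref{eq:fp} always has a solution.

\begin{assu}[uniqueness]\label{A2}
We have $n/p\to\delta\in(0,\infty)$. The function $\Gamma_{\delta,0}$ has exactly one zero $V_*$ in $[0,1]$, and $\Gamma_{\delta,0}'(V_*)>0$.
\end{assu}

We count arithmetic operations, draws of scalar Gaussian or uniform variables, and evaluations of elementary functions and of $\ell,\partial_z\ell,\phi,\psi,I$.

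\begin{thm}\label{thm:main}
Grant Assumptions \ref{A1} and \ref{A2}. There is a randomised algorithm which, given $(X,Y)$, uses at most $p^C$ operations and returns $\hat\theta\in\R^p$ and $\hat Z>0$ such that for every $c_0>0$
\[
\sup_{\theta_0:\,||\theta_0|-\sqrt p|\le c_0}\E_{\theta_0}\Bigl[\bigl\|\mathcal L(\hat\theta|X,Y)-\Pi(\cdot|X,Y)\bigr\|_{\rm TV}+\min\bigl(1,|\hat Z/Z-1|\bigr)\Bigr]\longrightarrow0 .
\]
The same holds if $\theta_0$ is drawn from the prior.
\end{thm}

Averaging independent outputs therefore computes the posterior probability of any given set, and the posterior mean of any given function bounded by one, with vanishing error. Until the last step of the proof, the true parameter is drawn from $\Pi$ and is denoted by $\theta^*$.

\subsection{A path of posteriors without phase transition}\label{sec:path}

Let $W_t=t\theta^*+B_t$, with an independent Brownian motion $B$ in $\R^p$. The posterior given the first $k$ observations and $(W_s)_{s\le t}$ is
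\[
\mu_{k,t}(d\theta)=Z_{k,t}^{-1}e^{\ell_k(\theta)+W_t\cdot\theta-t|\theta|^2/2}\,\Pi(d\theta)\propto e^{-U(\theta)}d\theta .
\]
When $(k,t)$ is understood, brackets refer to $\mu=\mu_{k,t}$, and $X$ consists of the first $k$ rows. With $z_i=x_i\cdot\theta$ and $u_i=\partial_z\ell(Y_i,z_i)$ we have
\begin{equation}\label{eq:gradU}
\nabla U=(1+t)\theta-W_t-X^\top u,\qquad\la\nabla U\ra=0 .
\end{equation}
Let $m$ and $\Cov$ be the mean and covariance of $\mu$, and let $V(x)=(1-|x|^2/p)_+$. It is convenient to have bounded versions of these quantities:
\[
\sigma=\theta/|\theta|,\qquad b=\la\sigma\ra,\qquad\xi=\sigma-b,\qquad\Sigma=\la\xi\xi^\top\ra,\qquad S(k,t)=\tfrac1p+\E\|\Sigma\|_F^2 .
\]
Given the data, $\theta^*$ has law $\mu$. In particular,
\begin{equation}\label{eq:radial}
\E\la|\theta/\sqrt p-\sigma|^4\ra\le Cp^{-2}.
\end{equation}

\begin{lem}\label{lem:free}
For $\Delta\le1/p$, $T\le C$ and every $k$ we have $\Delta\sum_{0\le l\le T/\Delta}S(k,l\Delta)\le C/p$.
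\end{lem}

\begin{proof}
Let $\lambda_i$ be the eigenvalues of $\Cov$ at time $t$. The best linear predictor of $\theta^*$ from $W_{t+\Delta}-W_t$ reduces the mean squared error by $\sum_i\lambda_i^2/(\lambda_i+1/\Delta)\ge(\Delta/2)\sum_i\min(\lambda_i,p)^2$. The expected reductions add up to at most $p$. Moreover, $\|\Sigma\|_F^2\le C\min(1,\|\Cov\|_F^2/p^2)+C\la|\theta/\sqrt p-\sigma|^2\ra$. Conclude by \eqref{eq:radial}.
\end{proof}

Put $A_*=\delta I(V_*)=1/V_*-1$. For $h\in(0,1)$, call $(k,t)$ \emph{admissible} if $0\le k\le n$, $t\ge0$ and $|t-(1-k/n)A_*|\le h$. With $\lambda=k/n$ we have the identity
\[
\Gamma_{\lambda\delta,(1-\lambda)A_*}(V)=\lambda\,\Gamma_{\delta,0}(V)+(1-\lambda)(V/V_*-1).
\]
By Assumption~\ref{A2}, both $\Gamma_{\delta,0}(V)$ and $V/V_*-1$ have the sign of $V-V_*$ and modulus at least $c|V-V_*|$. Hence for all admissible pairs
\begin{equation}\label{eq:sign}
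\operatorname{sign}(V-V_*)\,\Gamma_{k/p,t}(V)\ge c|V-V_*|-2h,\qquad V\in[0,1].
\end{equation}
This remains true if $k$ is changed by one, and so do the two propositions below.

For given $(k,t)$, the AMP iteration starts from $V_0=1/(1+t)$, $m^0=V_0W_t$, $g^{-1}=0$. With $A_l=(k/p)I(V_l)$ it reads
\begin{equation}\label{eq:amp}
g^l=\phi(Xm^l-V_lg^{l-1},V_l),\quad V_{l+1}=\frac1{1+t+A_l},\quad m^{l+1}=V_{l+1}\bigl(W_t+X^\top g^l+A_lm^l\bigr).
\end{equation}
After $L$ steps set $\bar m=m^L$, and let $P$ be the orthogonal projection onto
\[
\mathcal V=\operatorname{span}(m^0,\dots,m^L,X^\top g^0,\dots,X^\top g^{L-1}).
\]
We call $(\bar m,P)$ the \emph{reference} at $(k,t)$.

The Langevin diffusion $d\vartheta_s=-\nabla U(\vartheta_s)ds+\sqrt2\,d\tilde B_s$ is reversible for $\mu$. Its semigroup is $T_s=e^{-s\mathcal A}$, where $\la f,\mathcal Af\ra=\|\nabla f\|^2$. Started from $\vartheta_0=\theta^*$, it is stationary given the data. The first proposition says that it forgets its starting point in constant time, up to a small constant error.

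\begin{prop}\label{prop:macro}
For every $\eps\in(0,1/2)$ there are $h\le\eps$, $s_0<\infty$ and $L\le C\log(1/\eps)$ with the following property. Let $(k,t')$ and $(k,t)$ be admissible, $t'\le t$, let $\bar m$ be the reference at $(k,t')$, and let $\mu=\mu_{k,t}$, $s\ge s_0$. With probability at least $1-p^{-3}$, each of
\begin{gather*}
|m-\bar m|/\sqrt p,\qquad|b-\bar m/\sqrt p|,\qquad\|\Sigma\|_F,\qquad\|\Cov\|_F/p,\qquad|\xi(\vartheta_0)\cdot\xi(\vartheta_s)|,\\
|V(m)-V_*|,\qquad|1-|b|^2-V_*|,\qquad\bigl||\theta^*-\bar m|^2/p-V_*\bigr|
\end{gather*}
is at most $\eps$.
\end{prop}

The second proposition replaces the local curvature condition of \cite{NW,Alt}. It concerns an effective Hessian, not $\nabla^2U$, and it holds only up to a correction of finite rank.

\begin{prop}\label{prop:curv}
There are $c,M,\eps_1>0$ such that the following holds for all sufficiently small $\eps$, with $h,L$ as above. Let $(\bar m,P)$ be the reference at an admissible $(k,t')$. With probability at least $1-C_\eps/p$ we have $\|X\|_{\rm op}\le C$ and
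\[
(1+t')I_p+X^\top\diag\bigl(D_{Y_i}(\hat z_i,\hat V_i)\bigr)X+MP\succeq cI_p
\]
for all $\hat z\in\R^k$, $\hat V\in[0,1]^k$ with $|\hat z-X\bar m|\le\eps_1\sqrt p$ and $\max_i|\hat V_i-V_*|\le\eps_1$.
\end{prop}

Both are proved in Section~\ref{sec:proofs}. The accuracy $\eps$ will be a small constant. We approximate the admissible line by a staircase with $J$ steps. Choose $J$ so that $\kappa=(A_*+h/2)/J\le h/8$, and set
\[
n_j=\lfloor n(1-j/J)\rfloor,\qquad\Delta=\kappa/(2p),\qquad t_0=0 .
\]
Let $t_1,\dots,t_J$ be independent of everything else, with $t_j$ uniform on the $p$ multiples of $\Delta$ in $((j-\frac12)\kappa,j\kappa]$. All pairs with $n_j\le k\le n_{j-1}$ and $(j-2)_+\kappa\le t\le j\kappa$ are admissible. By Lemma~\ref{lem:free},
\begin{equation}\label{eq:randt}
\E S(k,t_j)\le C_\eps/p\qquad\text{for all }k,j .
\end{equation}

\subsection{Decorrelation of the Langevin diffusion}

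Let $R=(1+p\mathcal A)^{-1}$ be the transition operator of the diffusion over an exponential time with mean $p$. For functions with values in a Euclidean space put $\|f\|_R^2=\la f,Rf\ra$. This is the stationary autocorrelation of $f$. It is the square of a seminorm, $\|f-\la f\ra\|_R\le\|f\|_R\le\|f\|$, and by the spectral theorem
\begin{equation}\label{eq:dual}
\|f\|_R=\sup\bigl\{\la f,g\ra:\|g\|^2+p\|\nabla g\|^2\le1\bigr\}.
\end{equation}

\begin{thm}\label{thm:decor}
Grant Assumptions \ref{A1} and \ref{A2}, and let $\eps$ be small enough. Then for each $j\le J$
\[
\sum_{k=n_j}^{n_{j-1}}\E\bigl[\|\xi\|_R^2+\|\xi\otimes\xi\|_R^2\bigr]\le C_\eps,
\]
where the $k$th term refers to $\mu_{k,t_j}$.
\end{thm}

The proof uses two lemmas, which are proved in Section~\ref{sec:loo}. In the first, $\mu$ is any probability measure on $\R^p\setminus\{0\}$, $V=1-|b|^2$, and $R$ is any self-adjoint nonnegative Markov operator on $L^2(\mu)$. We write $Q=\xi(\theta)\cdot\xi(\theta')$, where $\theta\sim\mu$ and $\theta'\sim R(\theta,\cdot)$, and $\mathrm{Pr}_R$ for the law of this pair.

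\begin{lem}\label{lem:proj}
Let $G\sim N(0,I_p)$ and $\omega=G\cdot b$. Suppose $|\partial_w^if(\omega,w)|\le C(1+|w|)$ for $0\le i\le4$. Let $\bar f$, $\bar f'$ be the integrals of $f$, $\partial_wf$ against $N(0,V)(dw)$, and write $f$ for the function $\theta\mapsto f(\omega,G\cdot\xi)$.
\begin{enumerate}[label=(\roman*)]
\item We have $\E_G\|f-\bar f\|_R^2\le C(\|\xi\|_R^2+\|\xi\otimes\xi\|_R^2)$ and $\E_G[(\la f\ra-\bar f)^2+|\la f\xi\ra|^2]\le C\|\Sigma\|_F^2$.
\item If $\bar f=\bar f'=0$ for all $\omega$, then for every $\eps>0$
\begin{align*}
\E_G\|f\|_R^2&\le C\bigl(\|b\cdot\xi\|_R^2+\|\xi\otimes\xi\|_R^2\bigr),\\
\E_G\|f\xi\|_R^2&\le C\bigl(\|(b\cdot\xi)\xi\|_R^2+\eps\|\xi\otimes\xi\|_R^2+\mathrm{Pr}_R(|Q|>\eps)\bigr).
\end{align*}
\end{enumerate}
\end{lem}

The second lemma describes the effect of one observation. Let $\mathcal C$ be a $\sigma$-field such that, given $\theta^*$, the pair $(x_k,Y_k)$ is independent of $\mathcal C$. Let $\mu^0$ and $\mu$ be the laws of $\theta^*$ given $\mathcal C$ and given $(\mathcal C,x_k,Y_k)$. Quantities belonging to $\mu^0$ carry a superscript $0$. Put $V^0=1-|b^0|^2$, $\omega=\sqrt p\,x_k\cdot b^0$ and $S^0=1/p+\E\|\Sigma^0\|_F^2$.

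\begin{lem}\label{lem:loo}
With $\phi=\phi_{Y_k}(\omega,V^0)$,
\[
\E\bigl[(\la u_k\ra-\phi)^2+(\la z_k\ra-\omega-V^0\phi)^2+|b-b^0|^2\bigr]\le CS^0 .
\]
Moreover, $|b-b^0|^2\le C\min(\|\Sigma\|_{\rm op},\|\Sigma^0\|_{\rm op})$. If $|\varphi(\omega,y,V)|\le C(1+\omega^2)$, then
\[
\bigl|\E\varphi(\omega,Y_k,V^0)-\E\,\mathsf E_{V^0}\varphi(\cdot,\cdot,V^0)\bigr|\le C\sqrt{S^0}.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:decor}]
Condition on $t=t_j$ and let $n_j<k\le n_{j-1}$. Put $\alpha_k=\E\|\xi\|_R^2$ and $\beta_k=\E\|\xi\otimes\xi\|_R^2$. Let $\mathsf e$ denote any quantity bounded by $C_\eps S(k-1,t)$, which includes $C_\eps/p$. Throughout, $\Psi$ is either $1$ or $\xi$, so that $|\Psi|\le2$.

\emph{Step 1.} Let $(\bar m,P)$ be the reference at $(k,t')$, where $t'=t-\kappa/2$. The statistic $(W_t-W_{t'})/(t-t')$ estimates $\theta^*$ with a Gaussian error that is independent of $P$. As $P$ has rank at most $2L+1$, this gives $\E|P(\theta^*-m)|^2\le C_\eps$. So by \eqref{eq:radial} we have $\E\|P\xi\otimes\Psi\|_R^2\le\mathsf e$. Proposition~\ref{prop:macro} gives $|b-Pb|\le\eps$ with probability $1-p^{-3}$, and hence
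\begin{equation}\label{eq:long}
\E\|(b\cdot\xi)\Psi\|_R^2\le2\eps^2\E\|\xi\otimes\Psi\|_R^2+\mathsf e,\qquad\E\,\mathrm{Pr}_R(|Q|>\eps)\le s_0/p+p^{-3}\le\mathsf e .
\end{equation}
The same bounds hold for $k-1$ observations.

\emph{Step 2.} For $i\le k$ let $\omega_i$, $\hat V_i$, $\phi_i$ be the quantities $\omega$, $V^0$, $\phi$ of Lemma~\ref{lem:loo} when the $i$th observation is left out. Set
\[
\hat z_i=\omega_i+\hat V_i\phi_i,\qquad D_i=D_{Y_i}(\hat z_i,\hat V_i),\qquad\rho_i(\theta)=u_i-\phi_i+D_i(z_i-\hat z_i),
\]
and $H=(1+t)I_p+X^\top\diag(D_i)X$. By \eqref{eq:gradU},
\begin{equation}\label{eq:key}
H(\theta-m)=\nabla U+X^\top(\rho-\la\rho\ra).
\end{equation}
On the event of Proposition~\ref{prop:macro}, Lemma~\ref{lem:loo} gives $\max_i|\hat V_i-V_*|\le C\sqrt\eps$. The same lemma and Markov's inequality give $\P(|\hat z-Xm|>\eps_1\sqrt p/2)\le\mathsf e$. So Proposition~\ref{prop:curv} applies, and $\|(H+MP)^{-1}\|_{\rm op}\le C$ outside an event of probability $\mathsf e$. Write $\xi=(H+MP)^{-1}(H\xi+MP\xi)$ and use \eqref{eq:radial}, \eqref{eq:key} and the exchangeability of the observations. This yields
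\begin{equation}\label{eq:rec0}
\E\|\xi\otimes\Psi\|_R^2\le\frac Cp\E\|\nabla U\otimes\Psi\|_R^2+C\,\E\|\rho_k\Psi\|_R^2+C\,\E\la\rho_k\ra^2+\mathsf e .
\end{equation}
The third term is $\mathsf e$ by Lemma~\ref{lem:loo}. For the first, integration by parts and $\|\nabla\xi\|_F^2\le p/|\theta|^2$ give
\[
\la\nabla U\otimes\Psi,g\ra\le2\sqrt p\,\|\nabla g\|+\la p/|\theta|^2\ra^{1/2}\|g\| .
\]
By \eqref{eq:dual}, the first term is therefore at most $C/p$.

\emph{Step 3.} Let $\mu^0=\mu_{k-1,t}$ and $F(z)=e^{\ell(Y_k,z)}$. The density $d\mu/d\mu^0=F(z_k)/\la F(z_k)\ra^0$ is bounded above and below. So \eqref{eq:dual} implies $\|f\|_R\le C\|fF(z_k)\|_{R^0}$ for every $f$.

View $\rho_k$ as a function of $z_k$ and put $f(\omega,w)=(\rho_kF)(\omega+w)$, with $\omega=\omega_k$. If the tilted Gaussian law is centred at $a$ instead of $\omega$, then $\rho_k$ has mean
\[
\phi(a,V^0)-\phi_k+D_k\bigl(a+V^0\phi(a,V^0)-\hat z_k\bigr).
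\]
By the definition of $D$, this expression and its derivative in $a$ vanish at $a=\omega$. Hence $\bar f=\bar f'=0$.

Given the other data, $(G,Y_k)$ with $G=\sqrt p\,x_k$ has a bounded density with respect to $N(0,I_p)\otimes\nu$. Under this product law, replacing $z_k$ by $G\cdot\sigma=\omega+G\cdot\xi^0$ changes $\rho_kF$ by $O(p^{-1/2})$ in $L^2$, by \eqref{eq:radial}. Lemma~\ref{lem:proj}(ii) and \eqref{eq:long} for $\mu^0$ now show
\[
\E\|\rho_k\|_R^2\le C(\eps\alpha_{k-1}+\beta_{k-1})+\mathsf e,\qquad\E\|\rho_k\xi^0\|_R^2\le C\eps\beta_{k-1}+\mathsf e .
\]
To pass from $\xi^0$ to $\xi=\xi^0-(b-b^0)$, note that by Lemma~\ref{lem:loo}
\[
|b-b^0|^2\|\rho_k\|_R^2\le C\eps\|\rho_k\|_R^2+C\eps^{-1}\|\Sigma^0\|_F^2\la\rho_k^2\ra .
\]
The last term has expectation $\mathsf e$, as is seen by integrating first over $(x_k,Y_k)$.

\emph{Step 4.} Inserting these bounds into \eqref{eq:rec0} gives
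\[
\alpha_k\le C(\eps\alpha_{k-1}+\beta_{k-1})+\mathsf e,\qquad\beta_k\le C\eps(\alpha_{k-1}+\beta_{k-1})+\mathsf e ,
\]
where $C$ does not depend on $\eps$. For small $\eps$, the sequence $a_k=\sqrt\eps\,\alpha_k+\beta_k$ thus satisfies $a_k\le a_{k-1}/2+C_\eps S(k-1,t)$. Sum over $k$, use $a_{n_j}\le C$, and average over $t_j$ with \eqref{eq:randt}.
\end{proof}

\subsection{Generating the side information}

The algorithm has to simulate $W$ without knowing $\theta^*$. In stage $j$ it uses $k=n_{j-1}$ observations and the reference $(\bar m,P)$ at $(k,t')$, where $t'=t_{j-1}$. For a grid time $t=t'+l\Delta<t_j$ with $l\ge1$ define
\[
\check\theta=\frac{W_t-W_{t'}}{t-t'},\qquad\Phi(x)=(1+t)x-W_t-X^\top\psi(Xx,V(x))+M'P(x-\check\theta).
\]
Starting from $\bar m$, perform $\lceil C\log p\rceil$ steps $x\mapsto x-\eta\Phi(x)$, and let $\hat m_t$ be the projection of the result onto the ball of radius $2\sqrt p$. The constants $M'$ and $\eta$ are chosen below. For $l=0$ put $\hat m_t=0$. Summing over the grid times in $[t_{j-1},t_j)$, let
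\[
\mathcal G_j=\exp\sum_t\Bigl(\hat m_t\cdot(W_{t+\Delta}-W_t)-\frac\Delta2|\hat m_t|^2\Bigr),\qquad\Lambda_j=\log\frac{Z_{k,t_j}}{Z_{k,t_{j-1}}\,\mathcal G_j}.
\]
Thus $\Lambda_j$ is the log-likelihood ratio between the true law of $W$ in this stage and a Brownian motion with drift $\hat m$.

\begin{prop}\label{prop:side}
For small enough $\eps$ we have $\P(\Lambda_j>C_\eps\log p)\to0$.
\end{prop}

\begin{proof}
\emph{Step 1.} Work on the event that Proposition~\ref{prop:curv} holds and that the bounds of Proposition~\ref{prop:macro} hold at all grid times of the stage. Its probability tends to one. Fix a grid time, let $|x-m|\le\eps\sqrt p$ and put $v=x-m$. Since $x+m$ is within $3\eps\sqrt p$ of $2\bar m\in\mathcal V$,
\[
\sqrt p\,|V(x)-V(m)|\le|(x+m)\cdot v|/\sqrt p\le C(|Pv|+\eps|v|).
\]
The mean value theorem and Proposition~\ref{prop:curv} therefore give $|\Phi(x)-\Phi(m)|\le C|v|$ and
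\[
(\Phi(x)-\Phi(m))\cdot v\ge c|v|^2+(M'-M)|Pv|^2-C|v|(|Pv|+\eps|v|)\ge c|v|^2/2,
\]
for large $M'$ and small $\eps$. For small $\eta$, one step of the iteration thus leads to a point within distance $(1-c\eta/4)|v|+\eta|\Phi(m)|$ of $m$. If $|\Phi(m)|\le c\eps\sqrt p/4$, then all iterates stay within $\eps\sqrt p$ of $m$, and $|\hat m_t-m|\le C|\Phi(m)|+1$. Otherwise we use $|\hat m_t-m|\le4\sqrt p$. In both cases \eqref{eq:gradU} implies
\begin{equation}\label{eq:solver}
|\hat m_t-m|^2\le C_\eps\bigl(|\la u\ra-\psi(Xm,V(m))|^2+|P(m-\check\theta)|^2+1\bigr).
\end{equation}

\emph{Step 2.} By Lemma~\ref{lem:loo}, \eqref{eq:radial} and the definition of $\psi$, the first term in the bracket has expectation at most $CpS(k-1,t)$. By Lemma~\ref{lem:free} it contributes $O_\P(1)$ to $\Delta\sum_t|\hat m_t-m|^2$.

For the second term let $r$ be the rank of $P$, let $\mathcal F_l$ be generated by the data up to time $t=t'+l\Delta$, and put
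\[
N_l=|P(B_t-B_{t'})|^2/(l\Delta),\qquad\bar N_l=\E[N_l-r|\mathcal F_l].
\]
Jensen's inequality gives $\Delta|P(m-\check\theta)|^2\le(r+\bar N_l)/l$. Future increments of $B$ are independent of the past. So for $l'\le l$
\[
\E\bar N_l\bar N_{l'}=\E(N_l-r)\bar N_{l'}=(l'/l)\,\E\bar N_{l'}^2\le2(2L+1)\,l'/l .
\]
Hence $\E(\sum_l\bar N_l/l)^2\le C_\eps\log p$. The step $l=0$ contributes at most $4p\Delta$. In all, $\Delta\sum_t|\hat m_t-m|^2\le C_\eps\log p$ with probability tending to one.

\emph{Step 3.} Write $m_t$ for the mean of $\mu_{k,t}$, and keep $\hat m_t$ constant between grid times. The process $W_t-\int m_s\,ds$ is a Brownian motion $\bar B$ in the filtration of the data, and $d\log Z_{k,t}=m_t\cdot dW_t-|m_t|^2dt/2$ \cite[Chapter~7]{LS}. Therefore
\[
\Lambda_j=\int(m_t-\hat m_t)\cdot d\bar B_t+\frac12\int|m_t-\hat m_t|^2dt .
\]
As $m_t$ is a martingale with $\E|m_t|^2\le p$, freezing it between grid times costs at most $p\Delta\le1$ in expected integrated squared error. So the second integral is at most $C_\eps\log p$ with probability tending to one. It equals the quadratic variation of the first integral, which is then $o_\P(\log p)$.
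\end{proof}

\subsection{The algorithm and the proof of Theorem~\ref{thm:main}}

Fix $\eps$ small enough for the results above. One \emph{run} of the algorithm has three parts.
\begin{enumerate}[label=(\alph*)]
\item Draw $t_1,\dots,t_J$ and set $W_0=0$. For $j=1,\dots,J$, generate $W$ on the grid in $(t_{j-1},t_j]$ by $W_{t+\Delta}\sim N(W_t+\Delta\hat m_t,\Delta I_p)$.
\item Draw $\vartheta$ from the Gaussian law $\mu_{0,t_J}$.
\item For $j=J,\dots,1$ and $k=n_j,\dots,n_{j-1}-1$, run the Langevin diffusion for $\mu_{k,t_j}$ from $\vartheta$. Record its values $\vartheta^1,\dots,\vartheta^p$ at the times $p,2p,\dots,p^2$, and set
\[
\hat Z_{k+1}=\frac1p\sum_{l=1}^pe^{\ell(Y_{k+1},x_{k+1}\cdot\vartheta^l)} .
\]
Replace $\vartheta$ by one of the $\vartheta^l$, chosen with probability proportional to its term in this sum.
\end{enumerate}
The run returns the final $\vartheta$ and the weight
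\[
w=Z_{0,t_J}\prod_{j=1}^J\mathcal G_j^{-1}\prod_{k=1}^n\hat Z_k,\qquad\text{where}\quad Z_{0,t}=(1+t)^{-p/2}e^{|W_t|^2/(2+2t)} .
\]
We perform $N_{\rm run}$ independent runs. The output $\hat Z$ is the average weight, and $\hat\theta$ is the result of one run, chosen with probability proportional to its weight.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathbf Q$ be the law of all variables of one run, given $(X,Y)$. For the analysis, fill in $W$ between grid times by Brownian bridges.

\emph{Step 1.} Consider the following joint law $\P^\dagger$ of the data and a run. Draw the $t_j$, draw $\vartheta\sim\Pi$, and let $W_t=t\vartheta+B_t$. Then follow part (c), with one change. After recording $\vartheta^1,\dots,\vartheta^p$, replace $\vartheta$ by a \emph{uniformly} chosen $\vartheta^l$, and only then generate $(x_{k+1},Y_{k+1})$ from the model with parameter $\vartheta$.

By induction, at step $(j,k)$ the current $\vartheta$, the first $k$ observations and $(W_t)_{t\le t_j}$ have the joint law of Section~\ref{sec:path}, with $\vartheta$ in the role of $\theta^*$. Indeed, the diffusion preserves $\mu_{k,t_j}$, the new observation comes from the model, and passing from $j$ to $j-1$ only forgets part of $W$. In particular, $(X,Y)$ has its Bayesian law, and the final $\vartheta$ is an exact posterior draw.

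Let $\mathbf P$ be the law of the run given $(X,Y)$ under $\P^\dagger$. The diffusion paths have the same transition laws under $\mathbf P$ and $\mathbf Q$. Comparing the remaining factors shows $d\mathbf P/d\mathbf Q=w/Z$.

\emph{Step 2.} For the step $(j,k)$ put $\hat w_{k+1}=\hat Z_{k+1}Z_{k,t_j}/Z_{k+1,t_j}$. Since $Z=Z_{n_0,t_0}$ and $n_J=0$, the normalising constants telescope:
\[
\log(w/Z)=\sum_{j=1}^J\Lambda_j+\sum_{k=1}^n\log\hat w_k .
\]
By Step 1, Proposition~\ref{prop:side} applies to each $\Lambda_j$ under $\P^\dagger$.

For the second sum let $F(\theta)=e^{\ell(Y_{k+1},x_{k+1}\cdot\theta)}$, so that $\hat w_{k+1}=\hat Z_{k+1}/\la F\ra$. Given the past and the recorded points, $(x_{k+1},Y_{k+1})$ has density $\hat Z_{k+1}$ with respect to $N(0,I_p/p)\otimes\nu$. Write $\E'$ for the expectation when this pair is drawn independently from the product law instead. It follows that $\E^\dagger\prod_k\hat w_k^{-1}=1$ and
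\[
\E^\dagger\log\hat w_{k+1}\le\E'\frac{(\hat Z_{k+1}-\la F\ra)^2}{\la F\ra}\le\frac Cp+C\,\E'\|F-\la F\ra\|_R^2 .
\]
The last inequality holds because the recorded points are stationary given the data and $\la f,T_sf\ra\le\|f\|_R^2$ for $s\ge p$. By Lemma~\ref{lem:proj}(i) and \eqref{eq:radial}, the right-hand side is at most $C/p+C\,\E[\|\xi\|_R^2+\|\xi\otimes\xi\|_R^2]$. Theorem~\ref{thm:decor} now gives $\E^\dagger\sum_k\log\hat w_k\le C_\eps$. The negative part of this sum has expectation at most one, so its positive part is bounded in expectation too. We conclude that for some constant $C_1$
\begin{equation}\label{eq:weights}
\E\,\mathbf P(w/Z>p^{C_1})\to0 .
\end{equation}

\emph{Step 3.} Take $N_{\rm run}=\lceil p^{C_1+1}\rceil$ and write $\bar w=w/Z$, which has mean one under $\mathbf Q$. By Jensen's inequality, the law of the selected run has a density of at least $N_{\rm run}/(\bar w+N_{\rm run})$ with respect to $\mathbf P$. Its total variation distance from $\mathbf P$ is thus at most $\mathbf P(\bar w>p^{C_1})+1/p$. Truncating the weights at $p^{C_1}$, as in \cite{CD}, gives
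\[
\E\bigl[|\hat Z/Z-1|\,\big|\,X,Y\bigr]\le2\mathbf P(\bar w>p^{C_1})+p^{-1/2}.
\]
With \eqref{eq:weights} this proves the claim for $\theta_0\sim\Pi$ and exactly simulated diffusions.

On the event $\|X\|_{\rm op}\le C$, the map $\nabla U$ is $C$-Lipschitz and differs from $(1+t)\theta$ by at most $|W_t|+C\sqrt p$. So all second moments in a run are $O(p)$. The total simulated time is polynomial in $p$. By Girsanov's theorem and Pinsker's inequality, as in \cite{Dal}, we may replace all diffusions by the unadjusted Langevin algorithm with step size $p^{-C}$, at a total variation cost $o(1)$. The resulting algorithm uses polynomially many operations.

\emph{Step 4.} The algorithm and the posterior are equivariant under rotations of $\R^p$. So the expectation in the theorem is a function $e(|\theta_0|)$, and we have shown $\E e(|\theta^*|)\to0$. By Assumption~\ref{A1}, the second moment of the likelihood ratio between the parameters $\theta$ and $\theta'$ is at most $(1+C|\theta-\theta'|^2/p)^n$. The Cauchy--Schwarz inequality gives $e(r)\le C(c_0)\sqrt{e(r')}$ whenever $|r-r'|\le c_0+1$. Average over $r'=|\theta^*|$ on the event $|r'-\sqrt p|\le1$, whose probability is bounded below.
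\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Models with an informative first moment}

Suppose $I(1)>0$, as for binary regression with a strictly increasing link. At a zero $V$ of $\Gamma_{\delta,0}$ we have
\[
V\le\frac1{1+\delta I(1)},\qquad V\,\Gamma_{\delta,0}'(V)=1-\delta V^2|I'(V)| .
\]
If the derivative is positive at every zero, then the zero is unique. So Assumption~\ref{A2} holds as soon as $\delta\sup|I'|<(1+\delta I(1))^2$, and in particular for all small and all large $\delta$.

More precisely, it holds exactly when the curve $V\mapsto(1-V)/(VI(V))$ meets the level $\delta$ once and transversally. For a curve with a single fold, Theorem~\ref{thm:main} covers both sides of the fold, the upper one down to the AMP threshold. If there are several folds, it also covers the uniqueness intervals between them.

\subsection{Beyond the threshold of diffusion samplers}

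Let $Y_i\in\{0,1\}$ with success probability $\frac12+f(x_i\cdot\theta_0)$, where
\[
f(z)=\tfrac1{14}\bigl(2\sin z-e^{3/2}\sin2z\bigr).
\]
Then $|f|<0.47$ and $\E f(N)=\E f'(N)=\E f''(N)=0$. By \eqref{eq:info}, $I(1)=I'(1)=0$, while $I\not\equiv0$. Define
\[
\delta_{\rm loc}=\inf_{0<V<1}\frac1{V^2|I'(V)|},\qquad\delta_{\rm uniq}=\inf_{0<V<1}\frac{1-V}{VI(V)} .
\]
Assumption~\ref{A2} holds if and only if $\delta<\delta_{\rm uniq}$, in which case $V_*=1$. For $\delta>\delta_{\rm loc}$ the function $1/V-1-\delta I(V)$ is not monotone. If also $\delta<\delta_{\rm uniq}$, this function is positive on $(0,1)$, so $\Gamma_{\delta,t}$ has several zeros for some $t>0$. This is the obstruction to diffusion samplers described in \cite{GDKZ}.

We have $\delta_{\rm loc}|I'(v)|\le v^{-2}$, with strict inequality near $v=1$. Integrating over $[V,1]$ gives $\delta_{\rm loc}I(V)<1/V-1$ for all $V<1$. Since the infimum defining $\delta_{\rm uniq}$ is attained, $\delta_{\rm loc}<\delta_{\rm uniq}$. Theorem~\ref{thm:main} thus gives a polynomial time sampler in the nonempty window $(\delta_{\rm loc},\delta_{\rm uniq})$. For $\delta$ in the window, both Assumption~\ref{A2} and the obstruction persist if a small multiple of $\sin z$ is added to $f$. The posterior mean is then informative.

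\begin{rem}[outside the uniqueness regime]
Suppose \eqref{eq:fp} has two stable solutions. If AMP does not attain the Bayes risk, then an efficient sampler would give an estimator that beats all first order methods \cite{CMW}. If it does, then the posterior is predicted to shatter \cite{GDKZ}. Assumption~\ref{A2} also excludes an unstable solution $V=1$, as occurs for even links above the weak recovery threshold. We expect this last restriction to be technical.
\end{rem}

\section{Remaining proofs}\label{sec:proofs}

\subsection{Proofs of Lemmas~\ref{lem:proj} and \ref{lem:loo}}\label{sec:loo}

\begin{proof}[Proof of Lemma~\ref{lem:proj}]
We begin with (ii). Let $e$ be a unit vector with $b=|b|e$. Put $G_1=G\cdot e$, $\zeta=\xi\cdot e$, $\xi^\perp=\xi-\zeta e$ and $K=C(1+|G_1|)^3$. Since $|\sigma|=1$,
\[
v:=|\xi^\perp|^2=V-2\,b\cdot\xi-\zeta^2,\qquad|v-V|\le4|\zeta| .
\]
Condition on $G_1$, which determines $\omega$. Then $G\cdot\xi\sim N(G_1\zeta,v)$. Let $f_0(\theta)$ and $f_1(\theta)$ be the conditional means of $f$ and $\partial_wf$. Expand them in $(\zeta,v)$ around $(0,V)$, using the heat equation for derivatives in $v$. As $\bar f=\bar f'=0$,
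\[
f_0=-\bar f''\,b\cdot\xi+O(K\zeta^2),\qquad f_1=O(K|\zeta|),
\]
where $\bar f''$ is the Gaussian mean of $\partial_w^2f$.

For two points $\theta,\theta'$ the conditional covariance of $G\cdot\xi$ and $G\cdot\xi'$ is $Q-\zeta\zeta'$. Each derivative of $\E f(\theta)f(\theta')$ with respect to this covariance puts one derivative on each factor. Hence
\begin{align*}
\E[f(\theta)f(\theta')|G_1]&=f_0(\theta)f_0(\theta')+f_1(\theta)f_1(\theta')(Q-\zeta\zeta')+O\bigl(K^2(Q-\zeta\zeta')^2\bigr)\\
&=f_0(\theta)f_0(\theta')+O\bigl(K^2(Q^2+\zeta^2\zeta'^2)\bigr).
\end{align*}
Multiply by $\Psi(\theta)\cdot\Psi(\theta')$, where $\Psi\in\{1,\xi\}$, and integrate. Using the triangle inequality for $\|f_0\Psi\|_R$, we obtain
\[
\E_G\|f\Psi\|_R^2\le C\|(b\cdot\xi)\Psi\|_R^2+C\int(Q^2+\zeta^2\zeta'^2)\,|\Psi(\theta)\cdot\Psi(\theta')|\,d\,\mathrm{Pr}_R .
\]
Now $\int\zeta^2\zeta'^2\,d\,\mathrm{Pr}_R=\|\zeta^2\|_R^2\le\|\xi\otimes\xi\|_R^2=\int Q^2\,d\,\mathrm{Pr}_R$. For $\Psi=\xi$ use also $|Q|\le\eps+4\cdot\mathbf 1\{|Q|>\eps\}$. This proves (ii).

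For (i), apply (ii) to $f-\bar f-\bar f'w$, and note that $|\bar f'|\le C$ and $\E_G\|(G\cdot\xi)\Psi\|_R^2=\|\xi\otimes\Psi\|_R^2$. The second claim of (i) is the case $Rf=\la f\ra$ with $\eps=4$. There $\|\xi\|_R=0$ and $\|\xi\otimes\xi\|_R=\|\Sigma\|_F$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loo}]
Let $F(z)=e^{\ell(Y_k,z)}$. Then $d\mu/d\mu^0=F(z_k)/\la F(z_k)\ra^0$ is bounded above and below. The Cauchy--Schwarz inequality gives the deterministic bound on $b-b^0$.

Given $\mathcal C$, the pair $(G,Y_k)$ with $G=\sqrt p\,x_k$ has the bounded density $\la F(z_k)\ra^0$ with respect to $N(0,I_p)\otimes\nu$. So it suffices to bound errors under the product law. There, replacing $z_k$ by $\omega+G\cdot\xi^0$ costs $O(p^{-1/2})$ in $L^4$. Apply Lemma~\ref{lem:proj}(i) to $F(\omega+w)$, $wF(\omega+w)$ and $F'(\omega+w)$. Their Gaussian means are $\bar F$, $V^0\phi\bar F$ and $\phi\bar F$, with $\bar F\ge c$. Taking ratios, and using $b-b^0=\la F\xi^0\ra^0/\la F\ra^0$, gives the first claim.

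If the density $\la F\ra^0$ is replaced by $\bar F$, then $(\omega,Y_k)$ has the law defining $\mathsf E_{V^0}$. The last claim follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A concentration lemma}

Fix a time horizon for the diffusion. All our variables are functions of the \emph{input} $(\theta^*,B,\tilde B,(x_i,Y_i)_{i\le k})$. The distance $\mathsf d$ between two inputs is $p^{-1/2}$ times the sum of the Euclidean distance of the $\theta^*$, the uniform distances of the Brownian paths, and the square root of the number of indices $i$ at which $(x_i,Y_i)$ differ. Let $\mathcal K$ be the set on which $\|X\|_{\rm op}$ and the normalised sizes of $\theta^*,B,\tilde B$ are bounded by a large constant. Then $\P(\mathcal K^c)\le e^{-p}$.

On $\mathcal K$, changing $d$ observations changes $X^\top u$ by at most $C\sqrt d$, because $u$ is bounded. The same is true for the AMP vectors $X^\top g^l$. By Gr\"onwall's inequality and induction, the vectors $\vartheta_s/\sqrt p$ and $m^l/\sqrt p$ are bounded and Lipschitz for $\mathsf d$ on $\mathcal K$, for fixed $s$ and $l$. Likewise, deleting one observation changes them by $O(p^{-1/2})$.

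\begin{lem}\label{lem:conc}
Let $\varphi$ be a function of the input which is Lipschitz for $\mathsf d$ on $\mathcal K$ and has a bounded second moment, with constants not depending on $p$. For every $\eta>0$ there is $c'>0$ such that $\P(|\varphi-\E\varphi|>\eta)\le e^{-c'p}$.
\end{lem}

\begin{proof}
Let $\mathcal E$ be an event with $\P(\mathcal E)\ge e^{-ap}$, $a\le1$. Then $\P(\cdot|\mathcal E)$ has relative entropy at most $ap$. By the chain rule, this bounds both the entropy of the Gaussian part $(\theta^*,B,\tilde B)$ and the conditional entropy of the observations, which are independent given $\theta^*$.

Talagrand's transport inequality \cite{Tal96,FU} couples the Gaussian part to an unconditioned copy at mean distance $O(\sqrt{ap})$. Marton's inequality \cite{Mar} couples the observations to an independent sample from the model with the same $\theta^*$, changing $O(\sqrt a\,p)$ of them on average. A maximal coupling of the responses then passes to the other value of $\theta^*$. It changes $O(\sqrt a\,p)$ more observations, since $z\mapsto e^{\ell(y,z)}$ is Lipschitz. So $\P(\cdot|\mathcal E)$ and $\P$ can be coupled with $\E\mathsf d\le Ca^{1/4}$.

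Consequently, any two subsets of $\mathcal K$ of probability at least $e^{-ap}$ are at distance at most $Ca^{1/4}$. This gives exponential concentration around a median, and hence around the mean.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:macro}}

Let $q(s)=\E\,\vartheta_0\cdot\vartheta_s/p=\E\la\theta,T_s\theta\ra/p$. This function is nonincreasing, with values in $[0,1]$. Terms $o(1)$ below are uniform over admissible pairs.

\emph{Step 1.} Let $k\ge1$, and let $\vartheta^0$ be the diffusion for $\mu_{k-1,t}$, started at $\theta^*$, with semigroup $T^0$. Let $\mathcal C_s$ be generated by the data without the $k$th observation and by $\vartheta^0_s$. By reversibility, two independent draws from the law of $\theta^*$ given $\mathcal C_s$ are jointly distributed as $(\vartheta^0_0,\vartheta^0_{2s})$. By Lemma~\ref{lem:conc} and the remark on deleting an observation, their normalised inner product is $q(2s)+o(1)$ in $L^2$.

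So Lemma~\ref{lem:loo} applies to $\mathcal C_s$ with $S^0=o(1)$ and $V^0=1-q(2s)+o(1)$. For a function $g$ put $g_s=\E[g(\theta^*)|\mathcal C_s,x_k,Y_k]$. For $f=z_k\pm u_k$ the lemma and \eqref{eq:info} give
\begin{equation}\label{eq:fs}
\E f_s^2=1-V+(V\pm1)^2I(V)+o(1),\qquad V=1-q(2s).
\end{equation}

\emph{Step 2.} We compare with the diffusion for $\mu=\mu_{k,t}$. Condition on all the data, so that norms are conditional $L^2$-norms. The law of $\vartheta^0$ then has a density bounded above and below with respect to its stationary law. Let $s<\tau<s'$.

For $g=T_\tau f$ we have $\|g\|^2\le\la f,T_\tau f\ra$ and $\|\nabla g\|^2\le\|f\|^2/\tau$. Moreover,
\[
\|g(\theta^*)-g_s\|^2\le\|g(\vartheta^0_0)-g(\vartheta^0_s)\|^2\le Cs\|\nabla g\|^2 .
\]
Splitting $f=f_s+(f-f_s)$ gives
\[
\la f,T_\tau f\ra\le\|f_s\|\,\la f,T_\tau f\ra^{1/2}+C\|f\|^2\sqrt{s/\tau}.
\]
Conversely, write $f_{s'}=\chi(\vartheta^0_{s'})$ and let $g=T^0_{s'}\chi$. Then $\la f,g\ra=\|f_{s'}\|^2$, $\|g\|\le\|f_{s'}\|$ and $\|\nabla g\|^2\le C\|f\|^2/s'$. Since $\|g-T_\tau g\|^2\le\tau\|\nabla g\|^2$, splitting $g=T_\tau g+(g-T_\tau g)$ gives
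\[
\|f_{s'}\|^2\le\la f,T_\tau f\ra^{1/2}\|f_{s'}\|+C\|f\|^2\sqrt{\tau/s'}.
\]
Taking expectations, we find
\begin{equation}\label{eq:sandwich}
\E f_{s'}^2-C\sqrt{\tau/s'}\le\E\la f,T_\tau f\ra\le\E f_s^2+C\sqrt{s/\tau}.
\end{equation}

\emph{Step 3.} Let $K\ge2$ be an integer. There is $i\le3K-3$ with $q(K^i)-q(K^{i+3})\le1/K$. Take $(s,\tau,s')=(K^i,K^{i+1},K^{i+2})$ and $V=1-q(\tau)$. Subtracting the two cases of \eqref{eq:fs} and \eqref{eq:sandwich} yields
\[
\E\la u_k,T_\tau z_k\ra=VI(V)+O(K^{-1/2})+o(1).
\]
Next, $\nabla U=\mathcal A\theta$, so $0\le\la\nabla U,T_\tau\theta\ra\le\|\theta\|^2/\tau$. By \eqref{eq:gradU} and $\E W_t\cdot m=tp$, this means
\[
(1+t)q(\tau)-t-(k/p)\,\E\la u_k,T_\tau z_k\ra=O(1/K),
\]
where the last term on the left is absent for $k=0$. Hence $|\Gamma_{k/p,t}(V)|\le CK^{-1/2}$. By \eqref{eq:sign}, with $s_0=K^{3K}$,
\begin{equation}\label{eq:q}
q(s_0)\le q(\tau)\le1-V_*+C(h+K^{-1/2}).
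\end{equation}

\emph{Step 4.} Consider \eqref{eq:amp} at $(k,t')$. Since $I$ is nonincreasing, so is the sequence $V_l$, and $V_l-V_{l+1}=V_{l+1}\Gamma_{k/p,t'}(V_l)$. So \eqref{eq:sign} gives $|V_L-V_*|\le C(h+e^{-cL})$.

The state evolution theorem for generalised AMP \cite{JM,FVRS}, in the form with side information \cite{CMW}, states the following. If $k/p$ and $t'$ converge, then for each fixed $l$
\begin{equation}\label{eq:se}
|m^l|^2/p-(1-V_l)\to0,\qquad m^l\cdot\theta^*/p-(1-V_l)\to0\qquad\text{in probability}.
\end{equation}
The case $k/p\to0$ is immediate, as $|X^\top g^l|=o_\P(\sqrt p)$. Uniformity over admissible pairs follows by passing to subsequences.

These references write $Y_i=\mathsf y(x_i\cdot\theta^*,U_i)$ with independent noise $U_i$, and assume that $(\omega,z,U)\mapsto\phi_{\mathsf y(z,U)}(\omega,V_l)$ is Lipschitz. In our case this function is bounded, and Lipschitz in $\omega$ only. Mollifying it in $(z,U)$ keeps both properties and changes it arbitrarily little in $L^2$, locally uniformly in $\omega$. Finitely many iterates then change by an arbitrarily small multiple of $\sqrt p$. The state evolution parameters also change arbitrarily little, because Stein's lemma expresses them without derivatives in $z$. So \eqref{eq:se} holds here too.

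\emph{Step 5.} Put $\bar\xi=(\theta-\bar m)/\sqrt p$ and $\bar Q_s=\bar\xi(\vartheta_0)\cdot\bar\xi(\vartheta_s)$, and let $\eta=C(h+K^{-1/2}+e^{-cL})$. By \eqref{eq:q} and \eqref{eq:se} we have $0\le\E\bar Q_{s_0}\le\eta$. By Lemma~\ref{lem:conc}, outside an event of probability $e^{-c'p}$ we have $|\bar Q_{s_0}|\le2\eta$, and $|\bar m|^2/p$ and $|\theta^*-\bar m|^2/p$ are within $\eta$ of $1-V_*$ and $V_*$.

Let $i=2\lceil2\log_2p\rceil$. The conditional mean of $\bar Q_s^i$ given the data is $\la\bar\xi^{\otimes i},T_s\bar\xi^{\otimes i}\ra$, which is nonincreasing in $s$. Also $\E\bar Q_{s_0}^{2i}\le C_\eta^{\,i}$. So for all $s\in[s_0,\infty]$
\[
\E\bar Q_s^i\le\E\bar Q_{s_0}^i\le2(2\eta)^i ,
\]
where $s=\infty$ refers to two independent posterior draws. The conditional mean of $\bar Q_\infty^2$ is $\|\la\bar\xi\bar\xi^\top\ra\|_F^2$. By the Markov and Jensen inequalities, $|\bar Q_s|$ and $\|\la\bar\xi\bar\xi^\top\ra\|_F$ are at most $4\eta$ with probability $1-4p^{-4}$.

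The matrix $\la\bar\xi\bar\xi^\top\ra$ is the sum of $\Cov/p$ and $(m-\bar m)(m-\bar m)^\top/p$. Finally, $|\theta/\sqrt p-\sigma|\le\eta$ with probability exponentially close to one, both at $\vartheta_0,\vartheta_s$ and in posterior mean square. So every quantity in the proposition is $O(\sqrt\eta)$. Choose $h,K,L$ such that $\eta\le c\eps^2$. \qed

\subsection{Proof of Proposition~\ref{prop:curv}}

Let $H$ denote any of the matrices $(1+t')I_p+X^\top\diag(D_i)X$ in the statement, with $D_i=D_{Y_i}(\hat z_i,\hat V_i)$. We work on the event $\|X\|_{\rm op}\le C$, on which $\|H\|_{\rm op}\le C$.

\emph{Step 1.} Put $\bar D_i=D_{Y_i}((X\bar m)_i,V_*)$ and $d_i=\bar D_i/(1+V_*\bar D_i)$. By Proposition~\ref{prop:macro} and Lemma~\ref{lem:loo}, we have $V^0=V_*+O(\eps)$ and $(X\bar m)_k=\omega+V^0\phi+O(\eps)$ in $L^2$. Hence $d_k=-\phi'(\omega,V^0)+O(\eps)$ in $L^2$. The last part of Lemma~\ref{lem:loo} and \eqref{eq:info} show that $\E d_k$ and $\E d_k^2$ approach $I(V_*)$ and $-I'(V_*)$ as $\eps\to0$. So for any $\eps_1>0$ and small enough $\eps$, Lemma~\ref{lem:conc} gives, with probability exponentially close to one,
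\begin{equation}\label{eq:emp}
\Bigl|\frac1p\sum_id_i-\frac kpI(V_*)\Bigr|+\Bigl|\frac1p\sum_id_i^2+\frac kpI'(V_*)\Bigr|\le\eps_1 .
\end{equation}

\emph{Step 2.} Condition on $\theta^*$, $X\theta^*$, the responses, $W$, and the products $Xm^0,\dots,Xm^L$ and $X^\top g^0,\dots,X^\top g^{L-1}$. This fixes $\mathcal V$, the $d_i$ and the set of possible vectors $(D_i)$. Each vector in these products is determined by the earlier ones, so $X$ is a Gaussian matrix conditioned on linear constraints \cite{BM}. Let $\mathcal U=\operatorname{span}(g^0,\dots,g^{L-1})$. Then $\sqrt pX$ maps $(\mathcal V+\R\theta^*)^\perp$ into $\mathcal U^\perp$, and between these spaces it is a standard Gaussian matrix.

We use Gordon's comparison theorem \cite{Gor} in the following form. For a standard Gaussian $a\times a'$ matrix $\mathsf G$, a closed set $\mathcal S\subset\R^a$, and independent standard Gaussian vectors $\gamma\in\R^a$, $\chi\in\R^{a'}$,
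\[
\P(\mathsf Gv\in\mathcal S\text{ for some unit vector }v)\le2\,\P(\operatorname{dist}(\gamma,\mathcal S)\le|\chi|).
\]
As $\dim\mathcal U\le L$, we may complete $\gamma$ to a standard Gaussian vector in $\R^k$. Up to an error probability $C_\eps/p$, it then suffices to bound $1+t'+p^{-1}\sum_iD_iw_i^2$ from below for all $w$ with $|w-\gamma|^2\le(1+\eps_1)p$.

Let $V'=V_*+\iota$, where $\iota$ is small and $\eps_1\le\iota^2$. Then $1+V'D_i\ge c$, and minimising over each $w_i$ gives
\[
\frac1p\sum_iD_iw_i^2\ge\frac1p\sum_i\Bigl(D_iw_i^2+\frac{(w_i-\gamma_i)^2}{V'}\Bigr)-\frac{1+\eps_1}{V'}\ge\frac1p\sum_i\frac{D_i\gamma_i^2}{1+V'D_i}-\frac{1+\eps_1}{V'} .
\]
By Chebyshev's inequality, the following holds with probability $1-C_\eps/p$. First, $\sum_i\gamma_i^4\le Cp$, so replacing $D_i$ by $\bar D_i$ in the last sum costs $O(\eps_1)$, uniformly in $(\hat z,\hat V)$. Second, replacing $\gamma_i^2$ by $1$ afterwards costs at most $\eps_1$.

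Now $\bar D_i/(1+V'\bar D_i)=d_i-\iota d_i^2+O(\iota^2)$, and admissibility gives $1+t'+(k/p)I(V_*)=1/V_*+O(h)$. With \eqref{eq:emp} we obtain, for small $\eps$,
\[
1+t'+\frac1p\sum_iD_iw_i^2\ge\iota\bigl(V_*^{-2}+\delta I'(V_*)\bigr)-C\iota^2 .
\]
The bracket equals $\Gamma_{\delta,0}'(V_*)/V_*>0$. Fix $\iota$ and $\eps_1$ such that the right-hand side is a constant $c_1>0$. We have shown that with probability $1-C_\eps/p$
\begin{equation}\label{eq:hidden}
v^\top Hv\ge c_1|v|^2\qquad\text{for all }H\text{ and all }v\perp\mathcal V+\R\theta^* .
\end{equation}

\emph{Step 3.} It remains to remove the unknown direction $\theta^*$. Let $\mathcal H$ be the set of $\theta$ for which $|\theta-\bar m|^2\ge pV_*/2$ and \eqref{eq:hidden} holds with $\theta$ in place of $\theta^*$. This set depends only on the data, and $\theta^*$ is a posterior draw. So $\mu_{k,t'}(\mathcal H)\ge1/2$ with probability $1-C_\eps/p$.

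Let $v\perp\mathcal V$ be a unit vector. Since $\bar m\in\mathcal V$, on the event of Proposition~\ref{prop:macro}
\[
\bigl\la|P(\theta-\bar m)|^2+(v\cdot\theta)^2\bigr\ra\le|m-\bar m|^2+(2L+2)\|\Cov\|_{\rm op}\le CL\eps p .
\]
Hence the integrand is at most $CL\eps p$ for some $\theta\in\mathcal H$. As $L\eps\to0$, for small $\eps$ this $\theta$ satisfies $|\theta-P\theta|^2\ge pV_*/4$. So $v$ lies within $C\sqrt{L\eps}$ of $(\mathcal V+\R\theta)^\perp$, and $v^\top Hv\ge c_1/2$.

For a general vector $v$ this gives
\[
v^\top Hv\ge\tfrac12c_1|v|^2-C|Pv||v|\ge\tfrac14c_1|v|^2-M|Pv|^2,
\]
with $M$ independent of $\eps$. \qed

\begin{thebibliography}{99}\small
\bibitem{Alt} R. Altmeyer. Polynomial time guarantees for sampling based posterior inference in high-dimensional generalised linear models. Preprint, 2022.
\bibitem{BMNW} A. Bandeira, A. Maillard, R. Nickl, S. Wang. On free energy barriers in Gaussian priors and failure of cold start MCMC for high-dimensional unimodal distributions. \emph{Phil. Trans. R. Soc. A} 381, 2023.
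\bibitem{BKMMZ} J. Barbier, F. Krzakala, N. Macris, L. Miolane, L. Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{PNAS} 116, 2019.
\bibitem{BM} M. Bayati, A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inf. Theory} 57, 2011.
\bibitem{Cel} M. Celentano. Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy. \emph{Ann. Probab.} 52, 2024.
\bibitem{CMW} M. Celentano, A. Montanari, Y. Wu. The estimation error of general first order methods. \emph{COLT}, 2020.
\bibitem{CD} S. Chatterjee, P. Diaconis. The sample size required in importance sampling. \emph{Ann. Appl. Probab.} 28, 2018.
\bibitem{Chopin} N. Chopin. A sequential particle filter method for static models. \emph{Biometrika} 89, 2002.
\bibitem{CYL} H. Cui, Z. Yu, J. Liu. Sampling from the random linear model via stochastic localization up to the AMP threshold. arXiv:2407.10763.
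\bibitem{Dal} A. Dalalyan. Theoretical guarantees for approximate sampling from smooth and log-concave densities. \emph{J. R. Stat. Soc. B} 79, 2017.
\bibitem{DLSS} E. Davies, H. Lee, J. S. Sandhu, J. Shi. Potential Hessian ascent III: sampling the Sherrington--Kirkpatrick model at $\beta<1/2$. arXiv:2605.03718.
\bibitem{DHMR} H. Du, B. Huang, S. Mohanty, A. Rajaraman. Sampling from the Sherrington--Kirkpatrick model up to criticality. arXiv:2610.17717.
\bibitem{EMS} A. El Alaoui, A. Montanari, M. Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. \emph{FOCS}, 2022.
\bibitem{Eldan} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Relat. Fields} 176, 2020.
\bibitem{FVRS} O. Feng, R. Venkataramanan, C. Rush, R. Samworth. A unifying tutorial on approximate message passing. \emph{Found. Trends Mach. Learn.} 15, 2022.
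\bibitem{FU} D. Feyel, A. S. \"Ust\"unel. Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space. \emph{Probab. Theory Relat. Fields} 128, 2004.
\bibitem{GDKZ} D. Ghio, Y. Dandi, F. Krzakala, L. Zdeborov\'a. Sampling with flows, diffusion, and autoregressive neural networks from a spin-glass perspective. \emph{PNAS} 121, 2024.
\bibitem{Gor} Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Lecture Notes in Math.} 1317, 1988.
\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman, D. X. Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. \emph{STOC}, 2025.
\bibitem{HMP} B. Huang, A. Montanari, H. T. Pham. Sampling from spherical spin glasses in total variation via algorithmic stochastic localization. Preprint, 2024.
\bibitem{JM} A. Javanmard, A. Montanari. State evolution for general approximate message passing algorithms, with applications to spatial coupling. \emph{Inf. Inference} 2, 2013.
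\bibitem{LSS} H. Lee, J. S. Sandhu, J. Shi. Potential Hessian ascent IV: sampling the Sherrington--Kirkpatrick model at $\beta<1$. arXiv:2609.30590.
\bibitem{Li} Z. Li. Sampling in the replica symmetric regime: from $\mathbb Z_2$ synchronization to Sherrington--Kirkpatrick model. arXiv:2610.08199.
\bibitem{LS} R. Liptser, A. Shiryaev. \emph{Statistics of Random Processes I}. Springer, 2001.
\bibitem{Mar} K. Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inf. Theory} 32, 1986.
\bibitem{MS} A. Montanari, G. Semerjian. Rigorous inequalities between length and time scales in glassy systems. \emph{J. Stat. Phys.} 125, 2006.
\bibitem{MW1} A. Montanari, Y. Wu. Posterior sampling in high dimension via diffusion processes. arXiv:2304.11449.
\bibitem{MW2} A. Montanari, Y. Wu. Provably efficient posterior sampling for sparse linear regression via measure decomposition. Preprint, 2024.
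\bibitem{Neal} R. Neal. Annealed importance sampling. \emph{Stat. Comput.} 11, 2001.
\bibitem{NW} R. Nickl, S. Wang. On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. \emph{J. Eur. Math. Soc.} 26, 2024.
\bibitem{Tal96} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.
\bibitem{Tal} M. Talagrand. \emph{Mean Field Models for Spin Glasses}, Volume I. Springer, 2011.
\bibitem{Wang} S. Wang. Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability. arXiv:2601.09007.
\bibitem{ZK} L. Zdeborov\'a, F. Krzakala. Statistical physics of inference: thresholds and algorithms. \emph{Adv. Phys.} 65, 2016.
\end{thebibliography}

\end{document}
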